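\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\R{\mathbb R}
\def\bC{\mathbf C}
\def\G{\mathcal G}
\def\M{\mathcal M}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\PP{\mathcal P}
\def\e{\varepsilon}
\def\de{\delta}
\def\vphi{\varphi}
\def\pa{\partial}
\def\Div{{\rm div}\,}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[]{Uniqueness of tangent cones \\ for nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that if a minimizer of the $s$-perimeter has a tangent cone which is smooth away from its vertex, then that cone is the only one, and the minimizer converges to it smoothly at a logarithmic rate. This holds in every dimension, for every $s\in(0,1)$, both at a point and at infinity. In the lowest dimension in which singularities occur, it follows that all tangent cones are unique and that only finitely many densities are possible. The rate is a power of the radius when the Jacobi fields of the cross-section come from rotations, and we show that this is the case for the Simons cone.
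\end{abstract}

\section{Introduction}

The regularity theory of nonlocal minimal surfaces goes back to Caffarelli, Roquejoffre, and Savin \cite{CRS}. Given $s\in(0,1)$, the $s$-perimeter of $E\subset\R^n$ in an open set $\Omega$ is
\[
P_s(E;\Omega):=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}\frac{dx\,dz}{|x-z|^{n+s}}\,.
\]
One calls $E$ a {\it minimizer in $\Omega$} if $P_s(E;\Omega')<\infty$ and $P_s(E;\Omega')\le P_s(F;\Omega')$ whenever $E\Delta F\subset\Omega'\subset\subset\Omega$. We always choose the representative of $E$ whose topological and measure-theoretic boundaries agree. If $0\in\Omega\cap\pa E$, every sequence $r_h\to0$ has a subsequence along which $E/r_h$ converges in $L^1_{\rm loc}$ to a minimizing cone, called a {\it tangent cone} at $0$. For a nontrivial minimizer in $\R^n$, sequences $r_h\to\infty$ produce {\it tangent cones at infinity}. If a tangent cone at $0$ is a half-space, then $\pa E$ is smooth near $0$ \cite{CRS,BFV}. The following is known about the other cones.

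\smallskip
\noindent (a) They do not exist if $n=2$ \cite{SV}, nor if $n\le7$ and $s$ is close to $1$ \cite{CV}; see \cite{DSTV} for stable cones.

\noindent (b) D\'avila, del Pino, and Wei \cite{DdPW} constructed nonlocal Lawson cones and studied their stability; see also \cite{GQWZ}. Palatucci \cite{P} proved that one of them, in $\R^7$, is minimizing for small $s$.

\noindent (c) The Simons cone in $\R^8$ is minimizing. This was shown by Novaga and Paolini \cite{NP} for $s$ close to $1$, and by del Pino and Wei \cite{dPW} for every $s$.
\smallskip

Singular points thus occur for every $s$. The size of the singular set is estimated in \cite{CRS,MSW}, and its generic behavior is studied in \cite{DFV}. To describe a minimizer near a singular point, however, one has to know that the tangent cone does not depend on the sequence $r_h$. For the classical perimeter, and for cones with smooth cross-section, this was proved by Allard and Almgren \cite{AA} under an integrability assumption, and by Simon \cite{S} in general. To our knowledge, the question has remained open for the $s$-perimeter. Our first main result answers it.

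We say that a cone $\bC$ is {\it regular} if $\pa\bC\setminus\{0\}$ is a nonempty smooth hypersurface. Let $S:=\pa B_1$, $\Sigma:=S\cap\pa\bC$, and let $\nu$ be the outer unit normal to $\bC$. The map
\[
\Gamma(p,\xi):=\cos\xi\;p+\sin\xi\;\nu(p)\,,\qquad p\in\Sigma\,,\quad|\xi|\ \mbox{small}\,,
\]
gives normal coordinates around $\Sigma$ in $S$. For small $w:\Sigma\to\R$ we put $\Gamma_w(p):=\Gamma(p,w(p))$, and we denote by $\bC_w$ the cone obtained from $\bC$ by moving the boundary of its cross-section from $\Sigma$ to $\Gamma_w(\Sigma)$. A set $E$ is the {\it graph of $w=w(t,p)$ over an interval $I$} if
\[
E\cap\pa B_{e^t}=\bC_{w(t)}\cap\pa B_{e^t}\,,\qquad\forall t\in I\,.
\]

\begin{theorem}\label{thm 1}
Let $n\ge3$, $s\in(0,1)$, and let $E$ be a minimizer in a neighborhood of $0\in\pa E$. If some tangent cone $\bC$ to $E$ at $0$ is regular, then $\bC$ is the only tangent cone at $0$. Moreover, there exists $\mu=\mu(\bC,s)>0$ such that $E$ is the graph of a smooth function $w$ over a half-line $(-\infty,t_0)$, $t_0<0$, and
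\begin{equation}\label{log rate}
\|w\|_{C^k([t-1,t]\times\Sigma)}\le C_k\,|t|^{-\mu}\,,\qquad\forall t<t_0\,,\ k\in\mathbb N\,.
\end{equation}
The same conclusions hold, on a half-line $(t_0,\infty)$, for a minimizer in $\R^n$ having a regular tangent cone at infinity.
\end{theorem}

Let $n_s^*$ be the least dimension in which there is a minimizing cone with nonempty boundary that is not a half-space. By (a)--(c) we have $3\le n_s^*\le8$, with $n^*_s=8$ for $s$ close to $1$ and $n_s^*\le7$ for $s$ close to $0$. The {\it density} $\Theta(\bC)$ of a cone is the constant value of the monotone quantity \eqref{Phi} below.

\begin{corollary}\label{cor}
If $n=n_s^*$, then every minimizer has a unique tangent cone at each boundary point, and every nontrivial minimizer in $\R^n$ has a unique tangent cone at infinity. The densities of minimizing cones in $\R^n$ form a finite set.
\end{corollary}

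We next turn to the rate of convergence. The fractional mean curvature of $E$ at $x\in\pa E$ is
\[
H_E(x):={\rm p.v.}\int_{\R^n}\frac{\chi_{E^c}(z)-\chi_E(z)}{|x-z|^{n+s}}\,dz\,.
\]
It vanishes at the smooth boundary points of a minimizer \cite{CRS}. If $\bC$ is regular and $H_\bC=0$, the linearization at $w=0$ of $w\mapsto H_{\bC_w}\circ\Gamma_w$ annihilates the functions $p\mapsto Ap\cdot\nu(p)$, with $A$ skew-symmetric. We call $\bC$ {\it nondegenerate} if these functions make up its whole kernel.

\begin{theorem}\label{thm 2}
If the cone $\bC$ in Theorem \ref{thm 1} is nondegenerate, then \eqref{log rate} holds with $e^{-\mu|t|}$ in place of $|t|^{-\mu}$.
\end{theorem}

\begin{theorem}\label{thm 3}
For every $s\in(0,1)$ and $\ell\ge2$, the Simons cone $\{(x',x'')\in\R^\ell\times\R^\ell:|x'|<|x''|\}$ is nondegenerate.
\end{theorem}

\begin{remark}
Without further assumptions a power rate is not to be expected: for classical minimal surfaces, logarithmic rates were exhibited by Adams and Simon \cite{AS}. Our exponent $\mu$ is not explicit, and we claim no uniformity as $s\to1$. We do not treat cones with singular cross-section.
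\end{remark}

The proof has features in common with the method by which Figalli, Fusco, Maggi, Millot, and Morini \cite{FFMMM} proved the stability of balls. There, the regularity theory turns sets that are close in measure to a model set into normal graphs over it, and on such graphs the $s$-perimeter is expanded and its Hessian is treated as a hypersingular operator. We take similar steps for the cross-section of a cone. Unlike the ball, the cross-section is in general a saddle point, possibly degenerate, so that a second order expansion is not enough. In section \ref{section loj} we expand to all orders, and obtain a \L ojasiewicz inequality in place of the quadratic estimate of \cite[Theorem 2.1]{FFMMM}. The use of such an inequality, and its derivation by a Lyapunov--Schmidt reduction, are due to Simon \cite{S}; see also \cite{ESV}.

The second difficulty is that the equation $H_E=0$ couples all scales, and so it is not an evolution equation for the slices $E\cap\pa B_r$. In section \ref{section estimates} we compare the extension of $E$, on each half-sphere, with the extension of the cone over the corresponding slice. This shows that the slice is almost critical and has almost the right energy, with errors involving only a fixed range of scales. As in the work of Colding and Minicozzi \cite{CM}, we use the \L ojasiewicz inequality in discrete form, and let it absorb the small powers lost in interpolation. Theorem \ref{thm 1} is proved in section \ref{section thm1}. In section \ref{section thm2} we remove these losses for nondegenerate cones. Finally, in section \ref{section thm3} we prove Theorem \ref{thm 3} by comparing eigenvalues on spherical harmonics, in the spirit of \cite[Section 7]{FFMMM}.

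\section{A \L ojasiewicz-type result for the energy of cones}\label{section loj}

From now on $\bC$ is a regular cone with $H_\bC=0$. Constants $C$, $C_k$ may depend on $\bC$ and $s$, and may change from line to line. We fix $\beta\in(s,1)$, set
\[
\X:=C^{1,\beta}(\Sigma)\,,\qquad\Y:=C^{0,\beta-s}(\Sigma)\,,
\]
and write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\Sigma)$. The Caffarelli--Silvestre extension \cite{CS} of $f\in L^\infty(\R^n)$ is
\[
\PP f(x,y):=c_{n,s}\int_{\R^n}\frac{y^s\,f(z)}{(|x-z|^2+y^2)^{(n+s)/2}}\,dz\,,\qquad y>0\,.
\]
It solves $\Div(y^{1-s}\nabla\PP f)=0$ and has boundary values $f$. On the upper unit half-sphere $S_+\subset\R^{n+1}$ we use the measure $\sigma:=y^{1-s}\mathcal H^n$, and $\|\cdot\|$ denotes the norm of $L^2(\sigma)$. For $w$ small in $\X$, the function $V_w:=\PP\chi_{\bC_w}$ is homogeneous of degree zero. We regard it as a function on $S_+$ and define
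\[
\G(w):=\|\nabla V_w\|^2\,.
\]

To compute $\G$, consider for $j=0,1$ the kernels
\[
k_j(z):=\int_0^\infty\frac{\rho^{n-1-j}\,d\rho}{((1-\rho)^2+\rho z)^{(n+s)/2}}
={\rm B}(n-j,s+j)\;{}_2F_1\Big(n-j,s+j;\frac{n+1+s}2;1-\frac z4\Big)\,.
\]
They are holomorphic for ${\rm Re}\,z>0$. Since $(n-1+s)/2$ is not an integer, the connection formula for ${}_2F_1$ gives, near $z=0$,
\begin{equation}\label{kernel}
k_j(z)=z^{-(n-1+s)/2}\,a_j(z)+b_j(z)\,,\qquad a_j,b_j\ \mbox{analytic}\,,\quad a_j(0)>0\,.
\end{equation}
If $f$ is homogeneous of degree zero and smooth on $S$, then at $\omega\in S$ the function $(-\Delta)^{s/2}f$ is a constant multiple of ${\rm p.v.}\int_S(f(\omega)-f(\omega'))k_0(|\omega-\omega'|^2)\,d\omega'$. By Green's formula on $S_+$, $\|\nabla\PP f\|^2$ is then a constant multiple of $\iint|f(\omega)-f(\omega')|^2k_0$. By density, for some $c_0>0$,
\begin{equation}\label{energy}
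\G(w)=c_0\int_{S\cap\bC_w}\int_{S\setminus\bC_w}k_0(|\omega-\omega'|^2)\,d\omega\,d\omega'\,.
\end{equation}
Moreover, $V_w$ minimizes $\|\nabla v\|^2$ among functions with the same trace on $S$. Denoting by $J(p,\xi)=\det(\cos\xi\,{\rm Id}+\sin\xi\,D\nu(p))$ the Jacobian of $\Gamma$, we set
\[
\M(w):=c_0\,J(\cdot,w)\,H_{\bC_w}\circ\Gamma_w\,.
\]

\begin{theorem}\label{thm loj}
There exist $\e_0>0$ and $\theta\in(0,1/2]$ such that
\[
|\G(w)-\G(0)|^{1-\theta}\le C\,\|\M(w)\|_\Y\,,\qquad\mbox{whenever }\|w\|_\X\le\e_0\,.
\]
\end{theorem}

The proof rests on the next proposition. Mapping properties of the fractional mean curvature in H\"older spaces, similar to those in (ii), were obtained in \cite{CFW}.

\begin{proposition}\label{prop variation}
In a neighborhood of $0$ in $\X$ the following holds.

\noindent{\rm (i)} $D\G(w)[\vphi]=\langle\M(w),\vphi\rangle$.

\noindent{\rm (ii)} $\M:\X\to\Y$ is real analytic. Moreover, $\|\M(w)\|_{C^k}$ is bounded in terms of $\|w\|_{C^{k+2}}$.

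\noindent{\rm (iii)} $L:=D\M(0)$ is a symmetric elliptic pseudodifferential operator of order $1+s$. In particular, $\ker L$ is a finite dimensional subspace of $C^\infty(\Sigma)$, and $L(\X)$ is its $L^2$-orthogonal complement in $\Y$.
\end{proposition}

\begin{proof}
{\it Step one:} We regularize the kernel, as in \cite[Section 6]{FFMMM}. Replace $k_0(z)$ by $k_0(z+\e)$ in \eqref{energy}. The derivative of the resulting functional in the direction $\vphi$ is $c_0\int_\Sigma J(\cdot,w)(H^\e\circ\Gamma_w)\,\vphi$, where
\[
H^\e(\omega)=\int_S(\chi_{\bC_w^c}-\chi_{\bC_w})\,k_0(|\omega-\omega'|^2+\e)\,d\omega'=2\int_S(\chi_Q-\chi_{\bC_w})\,k_0(|\omega-\omega'|^2+\e)\,d\omega'\,,
\]
and $Q$ is the half-space tangent to $\bC_w$ at $\omega$. The part of $S\cap(Q\Delta\bC_w)$ within distance $\rho$ of $\omega$ has measure at most $C\rho^{n-1+\beta}$. As $\beta>s$, \eqref{kernel} shows that $H^\e\to H_{\bC_w}$ uniformly in $\omega$ and $w$. Integrating along segments and letting $\e\to0$, we find
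\begin{equation}\label{segment}
\G(w+\vphi)-\G(w)=\int_0^1\langle\M(w+\lambda\vphi),\vphi\rangle\,d\lambda\,.
\end{equation}
Thus (i) will follow from (ii), and $\G$ will be analytic too.

\medskip
\noindent{\it Step two:} We prove (ii). By the divergence theorem,
\begin{equation}\label{boundary formula}
H_F(x)=\frac2s\int_{\pa F}\frac{(z-x)\cdot\nu_F(z)}{|z-x|^{n+s}}\,d\mathcal H^{n-1}_z\,.
\end{equation}
We take $F=\bC_w$ and integrate along rays to get
\begin{equation}\label{link formula}
H_{\bC_w}(\Gamma_w(p))=\frac2s\int_\Sigma a_w(p,q)\,k_1(z_w(p,q))\,dq\,,
\end{equation}
where
\[
a_w(p,q):=(\Gamma_w(q)-\Gamma_w(p))\cdot N_w(q)\,,\qquad z_w(p,q):=(\Gamma_w(q)-\Gamma_w(p))\cdot(\Gamma_w(q)-\Gamma_w(p))\,.
\]
Here $N_w$ is the cross product of $\Gamma_w$ and of its $n-2$ derivatives along an orthonormal frame, oriented so that $N_0=\nu$. It is a polynomial in $\cos w$, $\sin w$, $\nabla w$ with smooth coefficients.

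These expressions make sense for complex valued $w$, with the dot product extended bilinearly. The identity $N_w(q)\cdot D\Gamma_w(q)=0$ persists. Therefore, if $\|w\|_\X$ is small and $d:=|p-q|$,
\[
|a_w|\le Cd^{1+\beta}\,,\qquad|\nabla_pa_w|\le Cd^\beta\,,\qquad|z_w-d^2|\le\frac{d^2}2\,,\qquad|\nabla_pz_w|\le Cd\,.
\]
By \eqref{kernel}, the integrand in \eqref{link formula} is bounded by $Cd^{\beta-s-(n-2)}$, and its gradient in $p$ by $Cd^{\beta-s-(n-1)}$. Recall that $\dim\Sigma=n-2$. To compare the integrals at two points $p,p'$ at small distance $h$, we use the first bound where $d\le Ch$ and the second one elsewhere. Both regions contribute at most $Ch^{\beta-s}$. Hence $\M$ is a bounded map from a ball of complex $\X$ into complex $\Y$. It is holomorphic at each fixed $p$, and so, by Cauchy's formula, it is holomorphic with values in $\Y$.

For the last claim in (ii), write $q=p+h$ in a chart. By Taylor's formula, the derivatives in $p$ of $a_w(p,p+h)$ up to order $k$ are $O(|h|^2)$. Those of $k_1(z_w(p,p+h))$ are $O(|h|^{1-n-s})$. The product is integrable in $h\in\R^{n-2}$, with bounds depending on $\|w\|_{C^{k+2}}$.

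\medskip
\noindent{\it Step three:} We prove (iii). At $w=0$, the derivatives of $\Gamma_w$ and $N_w$ in the direction $\vphi$ are $\vphi\,\nu$ and $-\nabla\vphi+\vphi\,((\Div_\Sigma\nu)\nu-q)$. Since $H_\bC=0$, \eqref{link formula} gives
\[
L\vphi(p)=\frac{2c_0}s\int_\Sigma\big[\vphi(q)-\vphi(p)-(q-p)\cdot\nabla\vphi(q)\big]\,k_1(d^2)\,dq+\int_\Sigma\big[K_1(p,q)\vphi(q)+K_2(p,q)\vphi(p)\big]\,dq\,.
\]
Each $K_i$ is the sum of $k_1(d^2)$ times a smooth function which is $O(d^2)$, and of $k_1'(d^2)$ times a smooth function which is $O(d^4)$. By \eqref{kernel}, all these kernels have, on the diagonal, asymptotic expansions in homogeneous terms. Hence $L$ is a pseudodifferential operator \cite[Chapter 7]{T}, and the second integral has order at most $0$. The principal symbol of the first one is a positive multiple of
\[
\int_{\R^{n-2}}\frac{e^{i\xi\cdot h}-1-i\,\xi\cdot h\,e^{i\xi\cdot h}}{|h|^{n-1+s}}\,dh=s\int_{\R^{n-2}}\frac{1-\cos(\xi\cdot h)}{|h|^{n-1+s}}\,dh=c\,|\xi|^{1+s}\,,\qquad c>0\,.
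\]
Thus $L$ is elliptic. It is symmetric because it represents $D^2\G(0)$. The remaining assertions are the Fredholm alternative for elliptic operators in H\"older spaces of non-integer order \cite[Chapter 13, Section 8]{T}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm loj}]
Let $\Pi$ be the $L^2$-orthogonal projection onto $\ker L$. By (iii), $\Pi+L:\X\to\Y$ is an isomorphism, so that $\Pi+\M$ has an analytic inverse $\Psi$ near $0$. The function $f:=\G\circ\Psi$ is analytic near $0$ in $\ker L$, and $\nabla f(0)=0$. By \L ojasiewicz's inequality \cite{L}, $|f(\xi)-f(0)|^{1-\theta}\le C|\nabla f(\xi)|$ near $0$, for some $\theta\in(0,1/2]$.

Given $w$, let $\xi:=\Pi w$ and $w^*:=\Psi(\xi)$. Since $w=\Psi(\xi+\M(w))$, we have $\|w-w^*\|_\X\le C\|\M(w)\|_\Y$. Consequently $\|\M\|_\Y\le C\|\M(w)\|_\Y$ on the segment joining $w$ to $w^*$. By \eqref{segment} and (i),
\[
|\G(w)-f(\xi)|\le C\|\M(w)\|_\Y^2\,,\qquad|\nabla f(\xi)|\le C\|\M(w^*)\|_\Y\le C\|\M(w)\|_\Y\,.
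\]
The theorem follows by combining these three inequalities.
\end{proof}

We shall also use that, for $w,w'$ small in $\X$,
\begin{equation}\label{lip}
\|V_w-V_{w'}\|\le C\,\|w-w'\|_{L^\infty(\Sigma)}\,.
\end{equation}
Indeed, let $\vartheta=(x,y)\in S_+$, and let $d\ge y$ be its distance from $\pa\bC_w\times\{0\}$. The derivative of $V_w(\vartheta)$ with respect to $w$ in the direction $\vphi$ is at most
\[
C\|\vphi\|_\infty\int_{\pa\bC_w}\frac{y^s\,|z|}{|\vartheta-(z,0)|^{n+s}}\,d\mathcal H^{n-1}_z\le C\|\vphi\|_\infty\frac{y^s}{d^{1+s}}\le\frac{C\|\vphi\|_\infty}d\,.
\]
Now $d$ is comparable to the distance of $\vartheta$ from $\Gamma_w(\Sigma)$, which has codimension two in $S_+$. Thus $\int d^{-2}\,d\sigma\le\int d^{-1-s}\,d\mathcal H^n\le C$, and \eqref{lip} follows.

\section{Uniform estimates for nearly conical minimizers}\label{section estimates}

Given a minimizer $E$, let $U:=\PP\chi_E$, $m:=n-s$, and
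\begin{equation}\label{Phi}
\Phi_E(r):=r^{-m}\int_{\{|(x,y)|<r,\;y>0\}}y^{1-s}\,|\nabla U|^2\,.
\end{equation}
We shall use the following known facts.

\smallskip
\noindent{\bf (R1)} \cite[Section 7]{CRS} If $E$ is a minimizer in $B_R$, then $U$ has locally finite weighted Dirichlet energy in the half-ball of radius $R$. It minimizes this energy among perturbations supported in a smaller half-ball whose trace is a characteristic function.

\noindent{\bf (R2)} \cite[Sections 3, 4, and 9]{CRS} Minimizers satisfy uniform density estimates, so that their local convergence in measure implies the local Hausdorff convergence of their boundaries. If minimizers $E_h$ in balls invading $\R^n$ converge in $L^1_{\rm loc}$ to $E$, then $E$ is a minimizer and $\Phi_{E_h}(r)\to\Phi_E(r)$.

\noindent{\bf (R3)} There is $\e_*=\e_*(n,s)>0$ with this property. If $E$ is a minimizer in $B_1$, $0\in\pa E$, and $B_1\cap\pa E\subset\{|x_n|\le\e_*\}$, then $B_{1/4}\cap\pa E$ is a graph whose $C^k$-norm is bounded in terms of $n$, $s$, and $k$, for every $k$. The $C^{1,\alpha}$-bound is \cite[Theorem 6.1]{CRS}, and the higher bounds are given by the Schauder bootstrap of \cite{BFV}.
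\smallskip

Set $u(t,\vartheta):=U(e^t\vartheta)$ for $\vartheta\in S_+$. A dot denotes $\pa_t$, and $\nabla u$ is the gradient on $S_+$. In these variables the Dirichlet energy is $\int e^{mt}(\|\dot u\|^2+\|\nabla u\|^2)\,dt$. By (R1), it is stationary under the flows of compactly supported vector fields tangent to $\{y=0\}$. Radial fields give the monotonicity identities (cf. \cite[Section 8]{CRS} and \cite{MSW})
\begin{equation}\label{mono}
m\,\Phi_E(e^t)=\|\nabla u(t)\|^2-\|\dot u(t)\|^2\,,\qquad\frac d{dt}\Phi_E(e^t)=2\,\|\dot u(t)\|^2\,,\qquad\mbox{for a.e. }t\,.
\end{equation}
In particular, $m\,\Theta(\bC)=\G(0)$. For a minimizer $E$ in $B_{e^8}$ we define
\[
D:=\sup_{|t|\le7}\|u(t)-V_0\|\,,\qquad\de^2:=\Phi_E(e^7)-\Phi_E(e^{-7})=2\int_{-7}^7\|\dot u\|^2\,dt\,.
\]
We write $A_\tau:=\{x\in\R^n:e^{-\tau}<|x|<e^\tau\}$ and $Z_\tau:=(-\tau,\tau)\times\Sigma$. Our first lemma recovers a function from a bounded portion of its extension.

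\begin{lemma}\label{lemma trace}
If $f\in L^\infty(\R^n)$ and $\phi\in C^2_c(A_6)$, then
\[
\Big|\int_{\R^n}f\,\phi\Big|\le C\,\|\phi\|_{C^2}\int_{A_6\times(0,1)}y^{1-s}\,|\PP f|\,.
\]
\end{lemma}

\begin{proof}
The function $g(y):=\int\PP f(x,y)\phi(x)\,dx$ satisfies $(y^{1-s}g')'=-y^{1-s}\int\PP f\,\Delta\phi\,dx$. As $y\to0$ we have $g(y)\to\int f\phi$ and $yg'(y)\to0$. Let $\psi\in C^\infty((0,\infty))$ be equal to $y^s$ for $y\le1/2$ and to $0$ for $y\ge1$. Two integrations by parts give
\[
s\int f\phi=\int_0^1\psi\,(y^{1-s}g')'\,dy-\int_{1/2}^1g\,(y^{1-s}\psi')'\,dy\,,
\]
and both terms satisfy the required bound.
\end{proof}

\begin{lemma}\label{lemma graph}
For every $\e>0$ there is $\eta>0$ with the following property. If $E$ is a minimizer in $B_{e^8}$ and $D\le\eta$, then $E$ is the graph of a function $w$ over $(-5,5)$, with $\|w\|_{C^2(Z_5)}\le\e$ and $\|w\|_{C^k(Z_5)}\le C_k$ for every $k$. Moreover,
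\begin{equation}\label{weak}
\Big|\int_{Z_5}w\,\vphi\Big|\le CD\,\|\vphi\|_{C^2}\,,\qquad\Big|\int_{Z_5}\dot w\,\vphi\Big|\le C\de\,\|\vphi\|_{C^2}\,,\qquad\forall\vphi\in C^2_c(Z_5)\,.
\end{equation}
\end{lemma}

\begin{proof}
If $D\to0$ along a sequence $E_h$, Lemma \ref{lemma trace} shows that $\chi_{E_h}\to\chi_\bC$ weakly in $A_6$. The convergence is then in $L^1(A_6)$, as the limit is a characteristic function. By (R2), the boundaries converge locally in the Hausdorff sense. Thus (R3) applies, at a fixed scale, around every point of $\pa E_h$ in a neighborhood of $\overline{A_5}$. This gives the graphs, their $C^k$-bounds, and their convergence to zero in $C^2$.

Given $\vphi$, define $\phi(e^t\Gamma(p,\xi)):=e^{-nt}\vphi(t,p)\zeta_0(\xi)$, where $\zeta_0$ is a fixed cut-off function equal to $1$ near $\xi=0$. Then
\[
\int(\chi_E-\chi_\bC)\,\phi=\int_{Z_5}\vphi\,\mathsf v\,,\qquad\mathsf v(t,p):=\int_0^{w(t,p)}J(p,\xi)\,d\xi\,.
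\]
By Lemma \ref{lemma trace}, $|\int\vphi\,\mathsf v|\le CD\|\vphi\|_{C^2}$. Applying the same lemma to $(\chi_{e^{-\lambda}E}-\chi_E)/\lambda$ and letting $\lambda\to0$, we also get $|\int\vphi\,\dot{\mathsf v}|\le C\de\|\vphi\|_{C^2}$. Now $\mathsf v$ and $\dot{\mathsf v}$ are the products of $w$ and $\dot w$ with functions that are close to $1$ and bounded in $C^2$. Dividing $\vphi$ by these functions we obtain \eqref{weak}.
\end{proof}

From now on $\eta$ is so small that section \ref{section loj} applies to every $w(t)$. Weak bounds will be improved by interpolation. Let $O$ be either $\Sigma$ or some $Z_\tau$. Suppose that $|\int_Og\vphi|\le a\|\vphi\|_{C^2}$ for all $\vphi\in C^\infty_c(O)$, and that $\|g\|_{C^k(O)}\le C_kM$ for all $k$. Then, for $O'\subset\subset O$, $j\in\mathbb N$, and $\e\in(0,1)$,
\begin{equation}\label{interp}
\|g\|_{C^j(O')}\le C(O',j,\e)\,a^{1-\e}M^\e\,.
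\end{equation}
To see this, cut off $g$ and interpolate between $H^{-n-2}$ and $H^k$, with $k$ large. In particular,
\begin{equation}\label{half}
\|w\|_{C^k(Z_4)}\le C_k\,D^{1/2}\,.
\end{equation}

The next proposition compares $E$ with the cones over its slices.

\begin{proposition}\label{prop slices}
Let $E$ and $w$ be as in Lemma \ref{lemma graph}, let $\de\le1$, and set $\gamma:=\de+\|\dot w\|_{C^2(Z_1)}$. Then
\begin{align}
\|u(0)-V_{w(0)}\|&\le C\gamma\,,\label{est1}\\
|\Phi_E(1)-\Theta(\bC)|&\le C\sup_{|t|<1}|\G(w(t))-\G(0)|+C\gamma^2\,,\label{est2}\\
|\langle\M(w(0)),\vphi\rangle|&\le C\gamma\,\|\vphi\|_{C^1}\,,\qquad\forall\vphi\in C^\infty(\Sigma)\,.\label{est3}
\end{align}
\end{proposition}

\begin{proof}
Fix $\zeta\in C^\infty_c((-1,1))$ with $\int\zeta^2=1$, and set $v(t):=V_{w(t)}$ and $W:=u-v$.

\medskip
\noindent{\it Step one:} By \eqref{lip}, $\|\dot v\|\le C\gamma$ for $|t|<1$. Hence $W$ has finite energy on $(-1,1)\times S_+$, and its trace on $\{y=0\}$ vanishes. For a.e. $t$, the minimality of $v(t)$ and the Poincar\'e inequality give
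\begin{equation}\label{orth}
\int\nabla v\cdot\nabla W\,d\sigma=0\,,\qquad\|W\|\le C\|\nabla W\|\,.
\end{equation}
We test the equation of $u$ with $e^{-mt}\zeta^2W$. By the first relation in \eqref{orth},
\[
\int\zeta^2\|\nabla W\|^2\,dt=\iint\dot u\,\big(m\zeta^2W-2\zeta\zeta'W-\zeta^2(\dot u-\dot v)\big)\,d\sigma\,dt\,.
\]
By the second one and Young's inequality,
\begin{equation}\label{W}
\int\zeta^2\,\|\nabla W\|^2\,dt\le C\gamma^2\,.
\end{equation}
Thus $\|W(t)\|\le C\gamma$ for some $|t|<1$. Since $\int_{-1}^1\|\dot W\|\,dt\le C\gamma$, we get \eqref{est1}. Next, \eqref{mono} and \eqref{orth} give
\[
m\,\Phi_E(e^t)=\G(w(t))+\|\nabla W(t)\|^2-\|\dot u(t)\|^2\,.
\]
We integrate against $\zeta^2$, and use \eqref{W} and $|\Phi_E(e^t)-\Phi_E(1)|\le\de^2$, to obtain \eqref{est2}.

\medskip
\noindent{\it Step two:} Given $\vphi$, consider the vector field $\vphi(p)\zeta_0(\xi)\pa_\xi$ on $S$. We extend it to a field $T$ tangent to $S_+$, with zero $y$-component and $\|T\|_{C^1}\le C\|\vphi\|_{C^1}$. For small $\lambda$, its flow $F_\lambda$ carries the cross-section of $\bC_{w(t)}$ to that of $\bC_{w(t)+\lambda\vphi}$. For $g$ on $S_+$ we have
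\[
\mathcal I(g):=\frac d{d\lambda}\Big|_{\lambda=0}\|\nabla(g\circ F_\lambda^{-1})\|^2=\int\big(|\nabla g|^2\,\Div T-2\,\nabla_{\nabla g}T\cdot\nabla g\big)\,d\sigma\,.
\]
Now $\G(w(t)+\lambda\vphi)\le\|\nabla(v(t)\circ F_\lambda^{-1})\|^2$, with equality at $\lambda=0$. Both sides are differentiable in $\lambda$, and therefore
\begin{equation}\label{inner1}
\langle\M(w(t)),\vphi\rangle=\mathcal I(v(t))\,.
\end{equation}
On the other hand, the stationarity of $u$ under the flow of $e^{-mt}\zeta^2T$ reads
\begin{equation}\label{inner2}
\int\zeta^2\,\mathcal I(u)\,dt=\iint\big(2(2\zeta\zeta'-m\zeta^2)\,\dot u\;T\cdot\nabla u-\zeta^2\,\dot u^2\,\Div T\big)\,d\sigma\,dt\,.
\end{equation}
Since $\|\nabla v\|$ and $\gamma$ are bounded, \eqref{W} gives $\int\zeta^2\|\nabla u\|^2\le C$. Hence the right-hand side of \eqref{inner2} is at most $C\de\|\vphi\|_{C^1}$ in absolute value. Moreover,
\[
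|\mathcal I(u)-\mathcal I(v)|\le C\|\vphi\|_{C^1}\,\|\nabla W\|\,(\|\nabla u\|+\|\nabla v\|)\,.
\]
By \eqref{W} and \eqref{inner1}, it follows that $|\int\zeta^2\langle\M(w(t)),\vphi\rangle\,dt|\le C\gamma\|\vphi\|_{C^1}$. Finally, Proposition \ref{prop variation}(ii) gives
\begin{equation}\label{Mlip}
\|\M(w(t))-\M(w(0))\|_\Y\le C\gamma\,,\qquad|t|<1\,,
\end{equation}
and \eqref{est3} is proved.
\end{proof}

\section{Proof of Theorem \ref{thm 1}}\label{section thm1}

We first bound the excess of density by a power of $\de$. What matters is that this power is larger than one.

\begin{proposition}\label{prop key}
There exist $\eta>0$ and $q\in(1,2)$ such that, if $E$ is a minimizer in $B_{e^8}$ with $D\le\eta$ and $\de\le1$, then
\begin{equation}\label{key}
|\Phi_E(1)-\Theta(\bC)|\le C\,\de^q\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta$ be as in Theorem \ref{thm loj}, and fix $\e>0$ such that $q:=(1-\e)^2/(1-\theta)>1$. Notice that $q\le2(1-\e)$. By \eqref{weak} and \eqref{interp}, $\gamma\le C\de^{1-\e}$. By Proposition \ref{prop variation}(ii), all the $C^k$-norms of $\M(w(0))$ are bounded. Thus \eqref{est3}, \eqref{interp}, and \eqref{Mlip} give
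\[
\|\M(w(t))\|_\Y\le C\gamma^{1-\e}\le C\de^{(1-\e)^2}\,,\qquad|t|<1\,.
\]
By Theorem \ref{thm loj}, $|\G(w(t))-\G(0)|\le C\de^q$. We conclude by \eqref{est2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 1}]
We treat the two cases together. Let $\varsigma=-1$ for tangent cones at $0$, and $\varsigma=1$ for tangent cones at infinity. Set
\[
f(t):=|\Phi_E(e^t)-\Theta(\bC)|\,,\qquad d(t):=\|u(t)-V_0\|\,.
\]
By assumption, $e^{-\tau_h}E\to\bC$ along a sequence with $\varsigma\tau_h\to\infty$. By dominated convergence, $d(\tau_h)\to0$. By (R2) and \eqref{mono}, $f$ decreases to zero as $\varsigma t\to\infty$.

\medskip
\noindent{\it Step one:} We show that $E$ stays close to $\bC$. Let $t_0:=\tau_h$, with $h$ large, and $t_j:=t_0+14\,\varsigma j$. Let $I_j$ be the closed interval with endpoints $t_j$ and $t_{j+1}$, and put
\[
f_j:=f(t_j)\,,\qquad\de_j^2:=f_j-f_{j+1}\le f_0\le1\,.
\]
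By \eqref{mono} and the Cauchy--Schwarz inequality, the oscillation of $d$ on $I_j$ is at most $3\de_j$.

Suppose that $d\le\eta$ on $I_j$. We rescale $E$ so that the midpoint of $I_j$ becomes $t=0$, and apply Proposition \ref{prop key}. This gives $f_{j+1}\le C\de_j^q$, and hence
\begin{equation}\label{discrete}
f_j=f_{j+1}+\de_j^2\le C\,\de_j^q\,.
\end{equation}
Let $\kappa:=1-1/q>0$. If $f_j>0$, concavity gives $f_j^\kappa-f_{j+1}^\kappa\ge\kappa f_j^{-1/q}\de_j^2$. Therefore, in any case,
\begin{equation}\label{length}
\de_j\le C\,(f_j^\kappa-f_{j+1}^\kappa)\,.
\end{equation}
It follows that, if $d\le\eta$ on $I_0,\dots,I_{j-1}$, then on $I_j$
\[
d\le d(t_0)+3\sum_{i\le j}\de_i\le d(t_0)+Cf_0^\kappa+3f_0^{1/2}\,.
\]
For $h$ large the right-hand side is less than $\eta$. By induction, $d\le\eta$ on every $I_j$, and \eqref{discrete} and \eqref{length} hold for every $j$.

\medskip
\noindent{\it Step two:} We derive the rate. By \eqref{discrete}, $f_j-f_{j+1}\ge c\,f_j^{2/q}$ for some $c>0$. As long as $f_{j+1}>0$, convexity then gives
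\[
f_{j+1}^{1-2/q}-f_j^{1-2/q}\ge\Big(\frac2q-1\Big)\,c\,.
\]
Thus $f_j\le Cj^{-q/(2-q)}$. Since $d$ tends to zero along a sequence, \eqref{length} yields
\begin{equation}\label{final}
\sup_{I_j}d\le3\sum_{i\ge j}\de_i\le Cf_j^\kappa\le Cj^{-(q-1)/(2-q)}\,.
\end{equation}
Lemma \ref{lemma graph} now applies at every scale with $\varsigma t$ large, and the resulting graph functions agree on overlapping intervals. By \eqref{half} and \eqref{final} we obtain \eqref{log rate}, with $\mu=(q-1)/(4-2q)$. In particular, $e^{-t}E\to\bC$ in $L^1_{\rm loc}$ as $\varsigma t\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By dimension reduction \cite[Section 10]{CRS}, a minimizing cone in $\R^n$ which is singular at a point other than the origin produces a singular minimizing cone in $\R^{n-1}$. Hence, for $n=n_s^*$, every minimizing cone with nonempty boundary is regular, and Theorem \ref{thm 1} always applies.

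Suppose that there are minimizing cones $\bC_h$, with nonempty boundaries, whose densities are pairwise distinct. Their $s$-perimeters are locally uniformly bounded, by comparison with $\bC_h\setminus B_R$. By (R2), a subsequence converges to a minimizing cone $\bC$ with $0\in\pa\bC$. For $E=\bC_h$ we have $\de=0$, and $D\to0$ as $h\to\infty$. Then \eqref{key} gives $\Theta(\bC_h)=\Theta(\bC)$ for large $h$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm 2}}\label{section thm2}

We shall prove \eqref{key} with $q=2$. To this end we need a linear version of \eqref{half}, which does not require nondegeneracy.

\begin{lemma}\label{lemma linear}
In the setting of Lemma \ref{lemma graph}, $\|w\|_{C^k(Z_2)}\le C_k\,D$ for every $k$.
\end{lemma}

\begin{proof}
Let $\zeta\in C^\infty_c((-4,4))$ be equal to $1$ on $[-3,3]$, and set $\tilde w:=\zeta(t)\,w$. For $\lambda\in[0,1]$, let $E_\lambda$ be the graph of $\lambda\tilde w$ over $\R$, and put
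\[
h_\lambda(t,p):=H_{E_\lambda}\big(e^t\,\Gamma(p,\lambda\tilde w(t,p))\big)\,.
\]

\noindent{\it Step one:} We linearize $h_\lambda$. We express it by \eqref{boundary formula} and differentiate twice in $\lambda$ under the integral sign. The numerator vanishes to second order on the diagonal for every $\lambda$, and hence so do its derivatives in $\lambda$. The computation in charts of Proposition \ref{prop variation}, step two, then gives $\|\pa_\lambda^2h_\lambda\|_{C^k(Z_4)}\le C_k\|\tilde w\|_{C^{k+2}}^2$. Since $h_0=0$, \eqref{half} implies
\begin{equation}\label{taylor}
\|h_1-\mathcal J\tilde w\|_{C^k(Z_4)}\le C_k\,D\,,\qquad\mathcal J\tilde w:=\pa_\lambda h_\lambda\big|_{\lambda=0}\,.
\end{equation}
The operator $\mathcal J$ depends only on $\bC$. By the computation of step three of the same proposition, now in dimension $n-1$ and with the kernel $|z-x|^{-n-s}$, it is an elliptic pseudodifferential operator of order $1+s$ on $Z_4$.

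\medskip
\noindent{\it Step two:} We estimate $h_1$. The function $g:=\chi_E-\chi_{E_1}$ vanishes on $A_3$. Since $H_E=0$, on $A_3\cap\pa E$ we have $H_{E_1}=2R$, where
\[
R(x):=\int_{\R^n}\frac{g(z)}{|x-z|^{n+s}}\,dz\,.
\]
The function $(x',y)\mapsto(|x'-z|^2+y^2)^{-(n+s)/2}$ is even in $y$ and, away from $(z,0)$, it solves $\Div(|y|^{1+s}\nabla\,\cdot\,)=0$. It therefore has the mean value property, with weight $y^{1+s}$, on half-spheres centered on $\{y=0\}$ that do not enclose $(z,0)$. Let $\psi$ be a smooth radial function on $\R^{n+1}$ with small support, suitably normalized. For $x\in A_{5/2}$ we get
\[
R(x)=\int_{\{y>0\}}\PP g(x',y)\,\psi(x'-x,y)\,y\,dx'\,dy\,.
\]
We split $\PP g=(U-V_0)-\PP(\chi_{E_1}-\chi_\bC)$. The contribution of $U-V_0$ is bounded in $C^k$ by $C_kD$. The other contribution has the form
\[
\int_{\R^n}(\chi_{E_1}-\chi_\bC)(z)\,\Xi(z-x)\,dz\,,
\]
where $\Xi$ is a fixed function with bounded derivatives of all orders. In normal coordinates, each derivative of this integral with respect to $x$ equals $\int w\,\vphi$ for some $\vphi$ supported in $Z_4$ and bounded in $C^2$. By \eqref{weak} it is at most $C_kD$. Hence $\|R\|_{C^k(A_{5/2})}\le C_kD$, and \eqref{taylor} gives
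\[
\|\mathcal J\tilde w\|_{C^k(Z_{5/2})}\le C_k\,D\,.
\]
By \eqref{weak} we also have $\|\tilde w\|_{H^{-n-2}}\le CD$. The lemma now follows from the interior estimates for $\mathcal J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 2}]
Let $E$ be as in Proposition \ref{prop key}. All our constants, as well as $\Theta(\bC)$, are unchanged if $\bC$ is rotated. In proving \eqref{key} we may thus assume that $\bC$ minimizes $D$ among its rotations.

\medskip
\noindent{\it Step one:} We prove that $D\le C\de$ if $\eta$ is small. By Lemma \ref{lemma linear}, \eqref{weak}, and \eqref{interp} with $M=D$,
\begin{equation}\label{gamma}
\gamma\le\de+C\sqrt{\de D}\,.
\end{equation}
Write $w_0:=w(0)$ and $w^\perp:=w_0-\Pi w_0$. Since $\|\M(w_0)-Lw_0\|_\Y\le C\|w_0\|_\X^2\le CD^2$, \eqref{est3} gives
\[
|\langle Lw_0,\psi\rangle|\le C(\gamma+D^2)\,\|\psi\|_{C^1}\,,\qquad\forall\psi\in C^\infty(\Sigma)\,.
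\]
Given $\vphi\in C^\infty(\Sigma)$, Proposition \ref{prop variation}(iii) provides $\psi$ with $L\psi=\vphi-\Pi\vphi$ and $\|\psi\|_{C^1}\le C\|\vphi\|_{C^2}$. Then $\langle w^\perp,\vphi\rangle=\langle Lw_0,\psi\rangle$. By \eqref{interp}, again with $M=D$,
\begin{equation}\label{perp}
\|w^\perp\|_\infty\le C\sqrt{(\gamma+D^2)\,D}\,.
\end{equation}
By nondegeneracy, $\Pi w_0(p)=Ap\cdot\nu(p)$ for a skew-symmetric matrix $A$ with $|A|\le CD$. The rotated cone $e^A\bC$ is of the form $\bC_{w'}$, where $\|w'-\Pi w_0\|_\infty\le CD^2$. By our choice of $\bC$, \eqref{est1}, and \eqref{lip},
\[
D\le\sup_{|t|\le7}\|u(t)-V_{w'}\|\le3\de+\|u(0)-V_{w_0}\|+\|V_{w_0}-V_{w'}\|\le C\big(\gamma+\|w^\perp\|_\infty+D^2\big)\,.
\]
By \eqref{perp}, \eqref{gamma}, and Young's inequality, $D\le C(\de+D^2)$. As $D\le\eta$, the claim follows.

\medskip
\noindent{\it Step two:} Now $\gamma\le C\de$ by \eqref{gamma}. Since $\M(0)=0$, \eqref{segment} and Lemma \ref{lemma linear} give
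\[
|\G(w(t))-\G(0)|\le C\|w(t)\|_\X^2\le C\de^2\,,\qquad|t|<1\,.
\]
By \eqref{est2}, \eqref{key} holds with $q=2$. We repeat the proof of Theorem \ref{thm 1} with $q=2$ and $\kappa=1/2$. In this case \eqref{discrete} gives $f_{j+1}\le(1-c)f_j$ for some $c>0$, so that $\sup_{I_j}d\le Cf_j^{1/2}$ decays exponentially. We conclude by \eqref{half}.
\end{proof}

\section{Proof of Theorem \ref{thm 3}}\label{section thm3}

We begin by identifying $L$ up to a potential, for any regular cone with $H_\bC=0$. Consider the operator
\[
\mathscr I\vphi(p):=2\,{\rm p.v.}\int_\Sigma(\vphi(p)-\vphi(q))\,k_0(|p-q|^2)\,dq\,.
\]
By \eqref{kernel}, it is a symmetric pseudodifferential operator of order $1+s$. If $\vphi$ vanishes near $p$, differentiating the definition of $H_{\bC_{\lambda\vphi}}(p)$ in $\lambda$ gives $L\vphi(p)=c_0\mathscr I\vphi(p)$. Hence $L-c_0\mathscr I$ is local and of order less than two, that is, it is a differential operator of order at most one. Being real and symmetric, it has order zero. Thus
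\begin{equation}\label{jacobi}
L=c_0\,\mathscr I+b\,,\qquad b\in C^\infty(\Sigma)\,.
\end{equation}
This is the form taken, on the cross-section, by the Jacobi operator of \cite{DdPW} and \cite[Theorem 6.1]{FFMMM}. Related spectral computations for Lawson cones can be found in \cite{DdPW,GQWZ}.

\begin{proof}[Proof of Theorem \ref{thm 3}]
The Simons cone is regular, and $H_\bC=0$ by symmetry. Its cross-section is
\[
\Sigma=\big\{(\omega_1,\omega_2)/\sqrt2:\omega_1,\omega_2\in S^{\ell-1}\big\}\,.
\]
The group $O(\ell)\times O(\ell)$ acts transitively on $\Sigma$, so the function $b$ in \eqref{jacobi} is constant.

Let $p=(\omega_1,\omega_2)/\sqrt2$ and $q=(\omega_1',\omega_2')/\sqrt2$. Writing the integrand of $k_0$ as a superposition of exponentials, we find a nonzero positive measure $\mathfrak m$ on $(0,\infty)$ such that
\[
k_0(|p-q|^2)=\int_0^\infty e^{\tau\,\omega_1\cdot\omega_1'}\,e^{\tau\,\omega_2\cdot\omega_2'}\,d\mathfrak m(\tau)\,.
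\]
Let $\alpha:=\ell/2-1$. By the Funk--Hecke formula, the kernel $e^{\tau\omega\cdot\omega'}$ acts on spherical harmonics of degree $i$ as multiplication by $(2\pi)^{\ell/2}\tau^{-\alpha}I_{\alpha+i}(\tau)$, where $I_\alpha$ is the modified Bessel function. We insert this in the quadratic form $\langle\mathscr I\vphi,\vphi\rangle=\iint|\vphi(p)-\vphi(q)|^2k_0$. It follows that the products $Y_i(\omega_1)Y_j(\omega_2)$ of spherical harmonics diagonalize $L$, with eigenvalues
\[
\Lambda_{ij}=b+c\int_0^\infty\tau^{-2\alpha}\big(I_\alpha^2-I_{\alpha+i}\,I_{\alpha+j}\big)\,d\mathfrak m\,,\qquad c>0\,.
\]
As $\nu(p)=(\omega_1,-\omega_2)/\sqrt2$, the functions $Ap\cdot\nu(p)$ are exactly the bilinear functions of $(\omega_1,\omega_2)$. They form the space with $i=j=1$. Hence $\Lambda_{11}=0$, and
\[
\Lambda_{ij}=c\int_0^\infty\tau^{-2\alpha}\big(I_{\alpha+1}^2-I_{\alpha+i}\,I_{\alpha+j}\big)\,d\mathfrak m\,.
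\]
For $\tau>0$, the sequence $I_{\alpha+i}(\tau)$ is positive and strictly decreasing in $i$, and Tur\'an's inequality $I_\alpha I_{\alpha+2}<I_{\alpha+1}^2$ holds \cite{TN}. By monotonicity, $\Lambda_{ij}<0$ if $i+j\le1$, and $\Lambda_{ij}>0$ if $i,j\ge1$ and $(i,j)\ne(1,1)$. By monotonicity and Tur\'an's inequality, $\Lambda_{i0}=\Lambda_{0i}>0$ for $i\ge2$. Therefore $\Lambda_{ij}=0$ only for $i=j=1$, and the cone is nondegenerate.
\end{proof}

\end{document}
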